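\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Vector bundles with unbounded curvature]{Spectral and algebraic limits of vector bundles with unbounded curvature under a lower Ricci bound}
\author{Claude}
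\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a compactness theorem for vector bundles with uniformly integrable curvature over noncollapsed manifolds with Ricci curvature bounded below. The limit is a bundle of the same rank with a metric connection, and the spectra of the connection Laplacians converge. The theorem covers bounded Yang-Mills energy in every dimension, and it fails if the curvature is only bounded in $L^1$. For Hermitian-Einstein bundles with bounded Chern numbers over polarized K\"ahler manifolds, we show that the limit is a polystable reflexive sheaf on the limit variety.
\end{abstract}
\maketitle

\section{Introduction}
The eigenvalues of the Laplacian $d^*d$ on functions behave well when a closed Riemannian manifold degenerates. Fukaya \cite{Fuk} proved their continuity in the measured Gromov-Hausdorff topology when the sectional curvature is bounded. Cheeger and Colding \cite{CC3} showed that a lower bound of the Ricci curvature is enough.

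Let $E$ be a Hermitian vector bundle with a metric connection $\nabla$ of curvature $F$, and denote by
\begin{align*}
0\le\lambda_1(\nabla)\le\lambda_2(\nabla)\le\cdots
\end{align*}
the eigenvalues of $\nabla^*\nabla$. Several authors have extended the theory to bundles. Lott \cite{Lott} studied Dirac-type operators under sectional curvature bounds. Honda \cite{Ho2} treated tensor bundles over noncollapsed manifolds with two-sided Ricci bounds. Kasue \cite{Kas} obtained precompactness with respect to a distance defined by heat kernels. Hattori \cite{Hat} proved spectral convergence under a lower Ricci bound when $F$ and $(d^\nabla)^*F$ are bounded in $L^\infty$, and applied it to Hermitian-Einstein bundles. His assumptions give a lower Ricci bound on the total space of the principal bundle, which reduces the problem to functions.

In gauge theory, however, a pointwise bound of $F$ is rarely available. The topology of a Hermitian-Einstein bundle controls only $\|F\|_{L^2}$, and the curvature does concentrate. Over a fixed manifold of dimension $m$, Uhlenbeck \cite{Uh} proved compactness under an $L^p$ bound with $p>m/2$. Nakajima \cite{Nak} and Tian \cite{Tian} treated Yang-Mills connections of bounded energy, and Petrache and Rivi\`ere \cite{PR} introduced weak connections with $L^2$ curvature in dimension greater than four. These works rely on the regularity of the base metric, which a lower Ricci bound does not provide.

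In this article the base and the curvature degenerate at the same time. Let $\mathcal{M}(m,\kappa,D,v)$, where $m\ge2$ and $v>0$, be the class of closed connected Riemannian manifolds with
\begin{align*}
\dim X=m,\quad {\rm Ric}\ge\kappa,\quad {\rm diam}\,X\le D,\quad \vol X\ge v.
\end{align*}
Connections on limit spaces and their convergence are defined in Section \ref{sec def}.

\begin{thm}\label{main1}
Let $X_i\in\mathcal{M}(m,\kappa,D,v)$ converge to $X$ in the Gromov-Hausdorff topology. Let $(E_i,\nabla_i)$ be Hermitian bundles of rank $r$ with metric connections over $X_i$, whose curvatures satisfy
\begin{align}
\lim_{K\to\infty}\sup_i\int_{X_i}(|F_i|-K)_+=0.\label{UI}
\end{align}
Then a subsequence converges to a Hermitian bundle $E$ of rank $r$ over $X$ with a maximal metric connection $\nabla$. In particular
\begin{align*}
\lim_{i\to\infty}\lambda_j(\nabla_i)=\lambda_j(\nabla)<\infty
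\end{align*}
for every $j$, and suitable orthonormal bases of eigensections converge strongly in $L^2$ together with their covariant derivatives.
\end{thm}

Condition \eqref{UI} holds if $\|F_i\|_{L^p}$ is bounded for some $p>1$, whatever the dimension is. If the energy is bounded, then the curvature and the Yang-Mills equation also pass to the limit (Proposition \ref{YM}). The theorem becomes false if \eqref{UI} is replaced by an $L^1$ bound. Unlike \cite{Hat} we exclude collapsing, and the theorem is false without this restriction too. See Examples \ref{ex1} and \ref{ex2}. The $L^1$ norm still controls the size of the eigenvalues.

\begin{thm}\label{main2}
There is $C=C(m,\kappa,D,v,r)$ such that every metric connection on a Hermitian bundle of rank $r$ over a manifold in $\mathcal{M}(m,\kappa,D,v)$ satisfies
\begin{align*}
C^{-1}j^{2/m}-1\le\lambda_j(\nabla)\le C\left(j^{2/m}+\|F\|_{L^1}\right)\qquad(j\ge1).
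\end{align*}
\end{thm}

The lower bound is a known consequence of Kato's inequality. An upper bound in terms of $\|F\|_{L^1}$ was obtained by Erd\H{o}s \cite{Er} for the first eigenvalue of a line bundle over a surface.

Next we consider Hermitian-Einstein bundles. Let $(X_i,\omega_i)$ be closed connected K\"ahler manifolds of complex dimension $n\ge2$, and let $L_i$ be Hermitian holomorphic line bundles such that
\begin{align}
F_{L_i}=-\sqrt{-1}\,\omega_i,\quad {\rm Ric}\ge\kappa,\quad {\rm diam}\,X_i\le D.\label{pol}
\end{align}
The volumes are at least $(2\pi)^n/n!$. We use the theorem of Donaldson and Sun \cite{DS}, as extended by Liu and Sz\'ekelyhidi \cite{LS}. After passing to a subsequence and replacing $(\omega_i,L_i)$ by $(k_1\omega_i,L_i^{k_1})$ for a fixed $k_1$, the bundles $L_i$ embed the $X_i$ in one projective space. The images converge to a normal variety, which is homeomorphic to the Gromov-Hausdorff limit $X$. We identify $X$ with this variety, and show that the limit bundle is algebraic as well.

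\begin{thm}\label{main3}
In this situation, let $E_i\to X_i$ be holomorphic Hermitian bundles of rank $r$ such that $\sqrt{-1}\Lambda F_i=\mu_i\,{\rm id}$ for constants $\mu_i$, and
\begin{align*}
|c_1(E_i)\cdot L_i^{n-1}|\le N,\quad {\rm ch}_2(E_i)\cdot L_i^{n-2}\ge-N.
\end{align*}
After passing to a subsequence, $\mu_i=\mu$ is independent of $i$, and $E_i\otimes L_i^k$ converges as in Theorem \ref{main1} for every $k\ge0$. The limit is the measurable bundle underlying $\cE(k)$, where $\cE$ is a reflexive algebraic sheaf of rank $r$ on $X$ with the following properties.
\begin{itemize}
\item[(1)] $H^0(X,\cE(k))={\rm Ker}(\nabla^*\nabla-\mu-nk)$ for every $k\ge0$.
\item[(2)] $\cE$ is slope polystable and $\deg\cE=\deg E_i$.
\item[(3)] The $E_i$ converge in a Quot scheme to a subsheaf $\cG\subset\cE$ with $\cG^{**}=\cE$. If $\cH$ is any limit of the $E_i$ in a Quot scheme which is a torsion-free slope semistable sheaf on $X$, then $\cE\cong({\rm gr}\,\cH)^{**}$. Here ${\rm gr}\,\cH$ is the sum of the Jordan-H\"older factors.
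\item[(4)] Outside an algebraic subset of codimension at least two, $\cE$ is locally free. There the metrics of $E_i$ converge locally uniformly, in holomorphic frames, to a continuous Hermitian metric on $\cE$.
\end{itemize}
\end{thm}

A holomorphic section on a K\"ahler manifold satisfies $\nabla^*\nabla s=\sqrt{-1}\Lambda F\,s$. Thus (1) expresses the Hermitian-Einstein equation on the limit. It also shows that the spectrum detects the defect $\cE/\cG$. For large $k$, exactly $\dim H^0(X,(\cE/\cG)(k))$ positive eigenvalues of $\db^*\db$ on $E_i\otimes L_i^k$ tend to zero.

Over a fixed projective manifold, the relation between analytic and algebraic limits is due to Li \cite{Li} and to Greb, Sibley, Toma and Wentworth \cite{GSTW}; see \cite{Zhou} for K\"ahler surfaces. Chen and Wentworth \cite{CW} studied degenerations to normal varieties. In these works the base metrics converge smoothly on a dense open set, and the limit sheaf comes from $\varepsilon$-regularity and the extension theorem of Bando and Siu \cite{BS}. Under \eqref{pol} the metric singularities of $X$ may be dense, and we use neither of these tools.

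The proofs are organized as follows. In Section \ref{sec hol} we estimate the mean holonomy of triangles by the $L^1$ norm of the curvature, using the charts of Cheeger, Jiang and Naber \cite{CJN}. In Section \ref{sec frame} we deduce the main estimate: there are almost unitary frames whose Dirichlet energy is bounded linearly by $\int|F|$. In Section \ref{sec eig} we prove Theorem \ref{main2} and construct the limit bundle. Theorem \ref{main1} is proved in Section \ref{sec main}, and Theorem \ref{main3} in Section \ref{sec HE}.

\section{Connections on Ricci limit spaces}\label{sec def}
Let $X_i\in\mathcal{M}(m,\kappa,D,v)$ converge to $X$. We embed these spaces isometrically in one compact metric space, in which they converge in the Hausdorff distance. The Riemannian measures converge to the $m$-dimensional Hausdorff measure of $X$, and almost every point of $X$ has tangent cone $\R^m$ \cite{CC1}. The space $X$ has a measurable cotangent bundle, a Sobolev space $H^1(X)$ and a Laplacian \cite{CC3}.

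We use strong and weak $L^2$ convergence of functions and tensors along $X_i\to X$, with the following properties \cite{CC3,Ho1,AH}.
\begin{itemize}
\item[(i)] A sequence bounded in $H^1$ has a strongly convergent subsequence. The limit is in $H^1(X)$, and the differentials converge weakly.
\item[(ii)] Every $f\in H^1(X,\C^r)\cap L^\infty$ is a strong limit of functions $f_i$ with $|f_i|\le\|f\|_{L^\infty}$ and $df_i\to df$ strongly.
\item[(iii)] $L^2(X)$ has an orthonormal basis of eigenfunctions, each of which is a uniform limit of uniformly Lipschitz eigenfunctions on $X_i$, after passing to a subsequence. The eigenvalues converge, and the differentials converge strongly. The span of this basis is dense in $H^1(X)$ and in $C(X)$.
\item[(iv)] Continuous functions of finitely many uniformly bounded, strongly convergent sequences of functions converge strongly. Products and contractions with uniformly bounded, strongly convergent tensors preserve both strong and weak convergence.
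\end{itemize}
We call the functions in (iii) \emph{test functions}.

A \emph{Hermitian bundle} over $X$ means a measurable field of finite dimensional Hermitian spaces. It has rank $r$ if almost all fibers have dimension $r$.

\begin{definition}
A \emph{metric connection} on $E$ is a closed, densely defined operator $\nabla\colon\cD(\nabla)\subset L^2(E)\to L^2(T^*X\otimes E)$ with the following properties. The bounded sections in $\cD(\nabla)$ form a core. For two such sections $s,t$ and a Lipschitz function $f$, we have $fs\in\cD(\nabla)$, $\langle s,t\rangle\in H^1(X)$ and
\begin{align}
\nabla(fs)=df\otimes s+f\nabla s,\quad d\langle s,t\rangle=\langle\nabla s,t\rangle+\langle s,\nabla t\rangle.\label{leib}
\end{align}
It is \emph{maximal} if no other metric connection extends it.
\end{definition}

\begin{definition}
We say that Hermitian bundles $E_i\to X_i$ \emph{converge} to $E\to X$ if we are given sections $e_{i,j}$ of $E_i$ and $e_j$ of $E$, for $j\ge1$, as follows. For each $j$ we have $\sup_i\|e_{i,j}\|_{L^\infty}<\infty$, the $e_j$ span almost every fiber, and $\langle e_{i,j},e_{i,k}\rangle\to\langle e_j,e_k\rangle$ strongly.
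\end{definition}

A \emph{test sequence} is a finite sum $\sum_jf_{i,j}e_{i,j}$ with $f_{i,j}\to f_j$ strongly. Its limit is $\sum_jf_je_j$. Such limits are dense in $L^2(E)$, and $L^2$ inner products of test sequences converge. We say that $s_i\to s$ \emph{strongly} if for each $\varepsilon>0$ there is a test sequence $t_i$, with limit $t$, such that
\begin{align*}
\|s-t\|_{L^2}+\limsup_i\|s_i-t_i\|_{L^2}<\varepsilon.
\end{align*}
An $L^2$-bounded sequence converges \emph{weakly} to $s$ if its inner products with test sequences converge to those of $s$. The same definitions apply to $E_i$-valued forms, with forms in place of the $f_{i,j}$.

This is a convergence of Hilbert spaces in the sense of Kuwae and Shioya \cite{KS}. So bounded sequences subconverge weakly, norms are weakly lower semicontinuous, and weak convergence together with convergence of norms implies strong convergence. Approximation by uniformly bounded test sequences extends the product rule in (iv) to sections. It also shows that $s_i\to s$ implies $|s_i|\to|s|$.

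\begin{definition}\label{def conv}
We say that $(E_i,\nabla_i)$ \emph{converges} to $(E,\nabla)$ if $E_i$ converges to $E$ and the following hold.
\begin{itemize}
\item[(a)] Every sequence with $\|s_i\|_{L^2}+\|\nabla_is_i\|_{L^2}$ bounded has a strongly convergent subsequence. Any such limit $s$ is in $\cD(\nabla)$, and $\nabla_is_i\to\nabla s$ weakly along the subsequence.
\item[(b)] Every $s\in\cD(\nabla)$ is a strong limit of sections $s_i$ with $\nabla_is_i\to\nabla s$ strongly.
\end{itemize}
\end{definition}

This implies the compact convergence, in the sense of \cite{KS}, of the spectral structures of $\nabla_i^*\nabla_i$ to that of $\nabla^*\nabla$.

\section{Holonomy of triangles}\label{sec hol}
In this section and the next, $(E,\nabla)$ is a smooth Hermitian bundle of rank $r$ with a metric connection over a closed Riemannian $m$-manifold. The constants $c,C>0$ depend only on $m$ and $r$. The operator norm is denoted by $\|\cdot\|$.

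\begin{definition}\label{def good}
A ball $B(p,\rho)$ is \emph{good} if ${\rm Ric}\ge-\rho^{-2}$ and there is a smooth embedding $u\colon B(p,6\rho)\to\R^m$ with the following property. For all $x\in B(p,\rho)$ and $0<t\le4\rho$ there is $T\in GL_m(\R)$ such that $w=T(u-u(x))$ satisfies, on $\overline{B(x,t)}$,
\begin{align*}
|dw^a|\le2\quad(1\le a\le m),\qquad \big||w(y)-w(z)|-d(y,z)\big|\le\frac{t}{100}.
\end{align*}
\end{definition}

Let $v_m$ be the volume of the unit ball in $\R^m$.

\begin{thm}[\cite{CC0,CC1,CJN}]\label{CJN}
There is $\delta=\delta(m)>0$ such that the following hold.
\begin{itemize}
\item[(1)] If ${\rm Ric}\ge-\delta R^{-2}$ and $\vol B(q,R)\ge(1-\delta)v_mR^m$, then $B(p,\rho)$ is good for all $p\in B(q,\delta R)$ and $\rho\le\delta R$.
\item[(2)] Let $X$ be a limit of manifolds in $\mathcal{M}(m,\kappa,D,v)$, and let $X^\circ$ be the open set of points of volume density greater than $1-\delta$. Then $X\setminus X^\circ$ has finite $(m-2)$-dimensional Hausdorff measure.
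\end{itemize}
\end{thm}

In (1), all small balls near $q$ are close to Euclidean balls, and $u$ is a harmonic splitting map. The transformation theorem \cite[Theorem 7.2]{CJN} gives $T$ such that $Tu$ is again a splitting map at scale $t$. The canonical Reifenberg theorem \cite[Theorem 7.10]{CJN} says that $u$ is a diffeomorphism onto its image. Part (2) is the measure estimate of \cite{CJN} for the quantitative stratum of codimension two.

Fix a good ball $B(p,1)$, and let $\ell$ be the pullback of Lebesgue measure by $u$. Since $w$ is an open embedding, we have
\begin{align}
\{|w|<t'-t/100\}\subset w(B(x,t'))\subset\{|w|<t'+t/100\}\qquad(t'\le t).\label{balls}
\end{align}
In particular
\begin{align}
\ell(B(x,t))\le C\ell(B(x,t/16))\qquad(x\in B(p,1),\ t\le4).\label{doubling}
\end{align}
For $y,z\in B(p,2)$, let $P(y,z)\colon E_z\to E_y$ be the parallel transport along the curve which $u$ maps to a line segment. This curve exists by \eqref{balls}. Put
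\begin{align*}
h(y,z,z')=\|P(y,z)P(z,z')-P(y,z')\|.
\end{align*}
We have no uniform bound for the matrices $T$. None is needed, because line segments and averages with respect to $\ell$ are unchanged by $T$.

\begin{lem}\label{hol}
For $x\in B(p,1)$ and $t\le4$, the average of $h$ over $B(x,t/2)^3$ with respect to $\ell^3$ is at most $Ct^{2-m}\int_{B(x,t)}|F|$.
\end{lem}
\begin{proof}
We use the coordinates $w$ attached to $(x,t)$, and write $|F|_w$ for the Euclidean norm of the coefficients $F_{ab}$. By \eqref{balls}, the triangles in question lie in $\{|w|<t\cdot 3/4\}\subset w(B(x,t))$. The holonomy of a metric connection around a triangle differs from the identity by at most the integral of the norm of the curvature over the triangle. Hence
\begin{align*}
h(y,z,z')\le Ct^2\int|F|_w(a_0y+a_1z+a_2z')\,da,
\end{align*}
where $a$ ranges over the standard $2$-simplex. For fixed $a$, one of the $a_j$ is at least $1/3$. We average over the corresponding vertex first. This bounds the average of $h$ by $Ct^{2-m}\int_{B(x,t)}|F|_w\,dw$. Finally,
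\begin{align*}
F_{ab}\,dw^1\wedge\cdots\wedge dw^m=\pm F\wedge\bigwedge_{c\neq a,b}dw^c
\end{align*}
and $|dw^c|\le2$. Therefore $|F|_w\,dw\le C|F|\,d\!\vol$.
\end{proof}

\section{Almost parallel frames}\label{sec frame}
The following estimate requires no smallness of the curvature.

\begin{thm}\label{frame}
Let $B=B(p,\rho)$ be a good ball and let $K\ge0$. There is a Lipschitz section $S$ of ${\rm Hom}(\C^r,E)$ over $B$ such that $\|S\|\le1$ and
\begin{align*}
\int_B\left(|\nabla S|^2+\rho^{-2}\|1-S^*S\|^2\right)\le CK^2\rho^{m+2}+C\int_{B(p,4\rho)}(|F|-K)_+.
\end{align*}
\end{thm}

By scaling we may assume $\rho=1$. Put $G(t)=\int_t^{20}\tau^{1-m}d\tau$. For a bounded function $f\ge0$ on $B(p,4)$, extended by zero, define
\begin{align*}
If(x)=\int d(x,y)^{1-m}f(y)\,dy,\qquad Gf(x)=\int G(d(x,y))f(y)\,dy.
\end{align*}
On $B$ the function $Gf$ is Lipschitz, and $|dGf|\le If$.

We first average parallel transport over random broken lines. Such families of curves go back to Semmes' proof of Poincar\'e inequalities \cite{Sem}.

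\begin{lem}\label{sigma}
There is a Lipschitz section $\sigma$ of ${\rm Hom}(\C^r,E)$ over $B$ with
\begin{align*}
\|\sigma\|\le1,\quad |\nabla\sigma|\le C\,I|F|,\quad \|1-\sigma^*\sigma\|\le C\,G|F|.
\end{align*}
\end{lem}
\begin{proof}
By Lemma \ref{hol} there is $o\in B(p,2)$ such that the $\ell^2$-average of $h(\cdot,\cdot,o)$ over $B(p,2)^2$ is at most $C\int_{B(p,4)}|F|$. Identify $E_o$ isometrically with $\C^r$. For $x\in B$ and $t_k=2^{-k}$, let $\beta_k^x$ be the probability measure proportional to $(1-d(x,\cdot)/t_k)_+\,\ell$. By \eqref{doubling}, its density with respect to $\ell$ is at most $C/\ell(B(x,4t_k))$. The derivative of the density in $x$ is at most $Ct_k^{-1}/\ell(B(x,4t_k))$. Both are supported in $\overline{B(x,t_k)}$. Put
\begin{align*}
U&=P(x,y_J)P(y_J,y_{J-1})\cdots P(y_1,y_0)P(y_0,o),\\
\sigma_J(x)&=\int U\,d\beta_0^x(y_0)\cdots d\beta_J^x(y_J).
\end{align*}
Write $y_{-1}=o$ and $y_{J+1}=x$. Omitting the vertex $y_k$ changes the unitary map $U$ by $h_k=h(y_{k+1},y_k,y_{k-1})$ in norm. By Lemma \ref{hol} and the choice of $o$, the mean of $h_k$ for $k<J$ is at most $Ca_k(x)$, where
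\begin{align*}
a_0=\int_{B(p,4)}|F|,\qquad a_k(x)=t_k^{2-m}\int_{B(x,4t_k)}|F|\quad(k\ge1).
\end{align*}
Since $u$ and $\nabla$ are smooth, $h_J=O(t_J^2)$ and $\nabla_xP(x,y_J)=O(t_J)$. The constants in these two terms may depend on $u$ and $\nabla$. In particular $\sigma_J$ converges uniformly to a section $\sigma$ with $\|\sigma\|\le1$.

Now differentiate $\sigma_J$. The derivative of $\beta_k^x$ has total mass zero. In the term containing it we may therefore subtract from $U$ the product with $y_k$ omitted. The bounds on the densities then give
\begin{align*}
|\nabla\sigma_J|\le C\sum_{k<J}t_k^{-1}a_k+O(t_J)\le C\,I|F|+O(t_J).
\end{align*}
Next let $U'$ be an independent copy of $U$. Then $1-\sigma_J^*\sigma_J$ is the mean of $\frac12(U-U')^*(U-U')$, so its norm is at most the mean of $\|U-U'\|$. We pass from $U$ to $U'$ by omitting and reinserting one vertex at a time, and obtain
\begin{align*}
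\|1-\sigma_J^*\sigma_J\|\le C\sum_{k<J}a_k+O(t_J^2)\le C\,G|F|+O(t_J^2).
\end{align*}
Letting $J\to\infty$ proves the lemma.
\end{proof}

The $L^2$ norm of $If$ is not controlled by $\|f\|_{L^1}$. We correct this with a weight like that in the zero modes of Aharonov and Casher \cite{AC}. The computation is a weighted version of Wolff's inequality \cite{HW}.

\begin{lem}\label{wolff}
We have $\int_Be^{-2Gf}(If)^2\le C\int f$.
\end{lem}
\begin{proof}
Put $a(x,t)=t^{2-m}\int_{B(x,t)}f$ and, for $y\in B(p,4)$ and $t\le20$,
\begin{align*}
\Psi(y,t)=\int_t^{20}a(y,\tau)\frac{d\tau}{\tau}=\int G(\max\{d(y,z),t\})f(z)\,dz.
\end{align*}
For $x\in B$ we have $If(x)\le C\int_0^{10}a(x,t)t^{-2}dt$. Hence
\begin{align*}
If(x)^2\le C\int_0^{10}\frac{a(x,t)}{t^2}\int_0^t\tau^{-m}\int_{B(x,\tau)}f(y)\,dy\,d\tau\,dt.
\end{align*}
Suppose $d(x,y)<t\le10$. Then $a(x,t)\le Ca(y,2t)$. For $z\in B(p,4)$ we also have $d(x,z)\le5$ and $d(x,z)\le2\max\{d(y,z),2t\}$. Since $G(\tau/2)\le CG(\tau)$ for $\tau\le5$, it follows that $2Gf(x)\ge c\Psi(y,2t)$. We insert these two bounds, integrate in $x$ first, and use $\vol B(y,\tau)\le C\tau^m$. This gives
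\begin{align*}
\int_Be^{-2Gf}(If)^2\le C\int f(y)\int_0^{10}e^{-c\Psi(y,2t)}a(y,2t)\frac{dt}{t}\,dy.
\end{align*}
The inner integral is at most $1/c$, because $\frac{d}{dt}\Psi(y,2t)=-a(y,2t)/t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{frame}]
Take $f=(|F|-K)_+$ on $B(p,4)$ and $S=e^{-Gf}\sigma$. By Lemma \ref{sigma},
\begin{align*}
|\nabla S|\le Ce^{-Gf}(K+If),\qquad \|1-S^*S\|\le\min\{1,C(K+Gf)\}.
\end{align*}
The second inequality implies $\|1-S^*S\|^2\le C(K^2+Gf)$. The result follows from Lemma \ref{wolff} and $\int_BGf\le C\int f$.
\end{proof}

\section{Convergence of eigensections}\label{sec eig}
From now on the constants may also depend on $\kappa,D,v$.

\subsection{Estimates of eigenvalues}
The heat kernel of $\nabla^*\nabla$ is dominated by the scalar heat kernel \cite{HSU}. The latter is at most $Ct^{-m/2}$ for $t\le1$ \cite{LY}. Taking $t=(1+\lambda_j)^{-1}$, we obtain for orthonormal eigensections $\phi_j$
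\begin{align}
j\le C(1+\lambda_j)^{m/2},\qquad\|\phi_j\|_{L^\infty}^2\le C(1+\lambda_j)^{m/2}.\label{kato}
\end{align}

\begin{proof}[Proof of Theorem \ref{main2}]
The lower bound is \eqref{kato}. For the upper bound, note that every manifold in the class has a point $q$ such that $B(p,\rho)$ is good for $p\in B(q,\rho_0)$ and $\rho\le\rho_0$, where $\rho_0>0$ is uniform. Otherwise we take a convergent sequence of counterexamples with $\rho_0\to0$. Volume convergence and Theorem \ref{CJN}(1), applied near a point of $X^\circ$, give a contradiction.

Put $N=\|F\|_{L^1}$. For $\rho\le\rho_0$ we can find at least $c\rho^{-m}$ points $p_a\in B(q,\rho_0)$ with disjoint balls $B(p_a,4\rho)$. At least half of these balls satisfy $\int|F|\le CN\rho^m$. On each such $B(p_a,\rho)$ we apply Theorem \ref{frame} with $K=0$. If $N\rho^2$ is small enough, the first column of $S$ has norm at least $1/2$ on half of $B(p_a,\rho/2)$, and its energy is at most $C\rho^{m-2}$. After multiplying by cutoff functions, we have at least $c\rho^{-m}/2$ disjointly supported sections with Rayleigh quotients at most $C\rho^{-2}$. Take $\rho^{-2}$ to be a large multiple of $j^{2/m}+N$ and apply the min-max principle.
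\end{proof}

\subsection{The limit bundle}
Let $X_i\to X$, and assume only that $\|F_i\|_{L^1}$ is bounded. In the spirit of \cite{Kas}, we first build a limit out of spectral data. Let $\phi_{i,j}$ be orthonormal eigensections. For fixed $j,k$ the functions $\langle\phi_{i,j},\phi_{i,k}\rangle$ are bounded in $H^1\cap L^\infty$, by Theorem \ref{main2} and \eqref{kato}. We pass to a subsequence along which they all converge strongly and $\lambda_j(\nabla_i)\to\lambda_j$.

The limit Gram matrix is positive semidefinite of rank at most $r$ almost everywhere. It is therefore the Gram matrix of bounded sections $\phi_j$ which span a Hermitian bundle $E$ with fibers of dimension at most $r$. Thus $E_i$ converges to $E$. We may also assume that $\nabla_i\phi_{i,j}$ converges weakly for each $j$.

A section $s_i$ is within $L^2$ distance $\lambda_{J+1}(\nabla_i)^{-1/2}\|\nabla_is_i\|_{L^2}$ of the span of the first $J$ eigensections. So by \eqref{kato}, sequences with bounded norm and energy subconverge strongly to elements of the closed span of the $\phi_j$. This applies to $f\phi_{i,j}$ for Lipschitz $f$. Hence the $\phi_j$ form an orthonormal basis of $L^2(E)$. Put
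\begin{align*}
Q(s)=\sum_j\lambda_j|(s,\phi_j)_{L^2}|^2,\qquad\cD=\{s;\,Q(s)<\infty\}.
\end{align*}
Expansion in eigensections shows that
\begin{align}
Q(s)\le\liminf_i\|\nabla_is_i\|_{L^2}^2\quad\text{whenever }s_i\to s.\label{lsc}
\end{align}
It also shows that every $s\in\cD$ has a \emph{recovery sequence}, that is, a sequence $s_i\to s$ with $\|\nabla_is_i\|_{L^2}^2\to Q(s)$.

The truncation $s\mapsto s/\max\{1,|s|/R\}$ preserves strong convergence and does not increase the energy on $X_i$. Hence it does not increase $Q$. It follows that bounded sections are dense in $\cD$ for the form norm, and that they have uniformly bounded recovery sequences.

\begin{prop}\label{nabla}
There is a linear map $\nabla\colon\cD\to L^2(T^*X\otimes E)$ such that $\nabla_is_i\to\nabla s$ weakly whenever $s_i\to s$ with bounded energy, also along subsequences. It satisfies $\|\nabla s\|_{L^2}^2\le Q(s)$, and \eqref{leib} holds for bounded $s,t\in\cD$.
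\end{prop}
\begin{proof}
Let $f,g$ be real test functions, with approximations $f_i,g_i$ as in (iii). Put $\theta_i=g_i\,df_i\otimes\phi_{i,j}$. Then $\theta_i$ converges strongly, and
\begin{align*}
\nabla_i^*\theta_i=d^*(g_i\,df_i)\,\phi_{i,j}-g_i\langle\nabla_i\phi_{i,j},df_i\rangle
\end{align*}
converges weakly. So $(\nabla_is_i,\theta_i)_{L^2}=(s_i,\nabla_i^*\theta_i)_{L^2}$ has a limit which depends only on $s$. The forms $g\,df\otimes\phi_j$ span a dense subspace. Hence $\nabla_is_i$ has a weak limit depending only on $s$, which we call $\nabla s$. A recovery sequence gives the inequality. The identities \eqref{leib} pass to the limit along uniformly bounded recovery sequences, by (i) and (iv).
\end{proof}

\section{Main result}\label{sec main}
Two things remain to be shown: the rank does not drop, and $Q(s)$ is not larger than $\|\nabla s\|_{L^2}^2$. Both follow from Theorem \ref{frame}.

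\begin{proof}[Proof of Theorem \ref{main1}]
Condition \eqref{UI} implies an $L^1$ bound, so Section \ref{sec eig} applies. Taking further subsequences does not change $E$, $Q$ or $\nabla$.

Fix a compact set $A\subset X^\circ$, a number $K\ge0$ and a small $\rho>0$. Let $\{p_a\}$ be a maximal $\rho/4$-separated subset of $A$, and take $p_{a,i}\in X_i$ converging to $p_a$. By Theorem \ref{CJN} and volume convergence, the balls $B_{a,i}=B(p_{a,i},\rho)$ are good for large $i$. There are at most $C\rho^{-m}$ of them, and the balls $B(p_{a,i},4\rho)$ have bounded overlap. Theorem \ref{frame} gives $S_{a,i}$ with
\begin{align}
\sum_a\int_{B_{a,i}}\left(|\nabla_iS_{a,i}|^2+\rho^{-2}\|1-S_{a,i}^*S_{a,i}\|^2\right)\le C\eta^2,\label{eta}
\end{align}
where
\begin{align*}
\eta^2=K^2\rho^2+\sup_i\int(|F_i|-K)_+.
\end{align*}
We cut off $S_{a,i}$ without changing it on $B(p_{a,i},3\rho/4)$. After passing to a subsequence, it converges strongly to some $S_a$ with $\|S_a\|\le1$ and with columns in $\cD$. By lower semicontinuity, the $S_a$ satisfy \eqref{eta} on the balls $B(p_a,2\rho/3)$.

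Where $\dim E_x<r$ we have $\|1-S_a^*S_a\|\ge1$. So the set of such points in $A$ has measure at most $C\rho^2\eta^2$. Letting $\rho\to0$ and exhausting $X^\circ$, we see that $E$ has rank $r$. In particular $\|1-S_aS_a^*\|=\|1-S_a^*S_a\|$.

Next we prove the following claim. \emph{Let $s$ be a bounded measurable section and let $\theta\in L^2(T^*X\otimes E)$. Suppose that for all bounded $t\in\cD$ we have $\langle s,t\rangle\in H^1(X)$ and}
\begin{align}
d\langle s,t\rangle=\langle\theta,t\rangle+\langle s,\nabla t\rangle.\label{weak}
\end{align}
\emph{Then $s\in\cD$ and $Q(s)\le\|\theta\|_{L^2}^2$.}

We may assume $|s|\le1$. By Theorem \ref{CJN}(2), we can cover $X\setminus X^\circ$ by finitely many balls of arbitrarily small radii $\rho_l$ with $\sum\rho_l^{m-2}$ bounded. This gives Lipschitz functions $0\le\chi\le1$, compactly supported in $X^\circ$, which are bounded in $H^1$ and tend to $1$ in $L^2$. Suitable convex combinations tend to $1$ in $H^1$. The pair $(\chi s,\chi\theta+d\chi\otimes s)$ again satisfies \eqref{weak}, and $Q$ is lower semicontinuous. We may therefore assume that $s$ vanishes outside a compact set $A\subset X^\circ$.

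Apply the above construction to $A$. On the ambient metric space choose $C/\rho$-Lipschitz functions $\chi_a\ge0$, supported in $\overline{B(p_a,\rho/2)}$, with $\sum\chi_a\le1$ everywhere and $\sum\chi_a=1$ near $A$. By \eqref{weak}, $f_a=S_a^*s$ is in $H^1(X,\C^r)$ and
\begin{align*}
|df_a|\le|\theta|+|\nabla S_a|.
\end{align*}
Take $f_{a,i}\to f_a$ as in (ii). The sections $s_i=\sum_a\chi_aS_{a,i}f_{a,i}$ converge strongly to $s'=\sum_a\chi_aS_aS_a^*s$, and $\|s'-s\|_{L^2}\le C\rho\eta$. We have
\begin{align*}
\nabla_is_i=\sum_a\chi_aS_{a,i}\,df_{a,i}+\sum_a\chi_a(\nabla_iS_{a,i})f_{a,i}+\sum_ad\chi_a\otimes S_{a,i}f_{a,i}.
\end{align*}
By convexity, the squared $L^2$ norm of the first sum is at most $\sum_a\int\chi_a|df_{a,i}|^2$. This tends to
\begin{align*}
\sum_a\int\chi_a|df_a|^2\le(\|\theta\|_{L^2}+C\eta)^2.
\end{align*}
The second sum has $L^2$ norm at most $C\eta$ by \eqref{eta}. For the third, choose $t_i\to s$ strongly, supported in the interior of $\{\sum\chi_a=1\}$. Then the sum equals $\sum_ad\chi_a\otimes(S_{a,i}f_{a,i}-t_i)$. The upper limit of its squared norm is at most
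\begin{align*}
C\rho^{-2}\sum_a\int_{B(p_a,2\rho/3)}|S_aS_a^*s-s|^2\le C\eta^2.
\end{align*}
By \eqref{lsc}, $Q(s')^{1/2}\le\|\theta\|_{L^2}+C\eta$. Let first $\rho\to0$ and then $K\to\infty$. By \eqref{UI} we have $\eta\to0$, and the claim follows.

For bounded $s\in\cD$, the claim with $\theta=\nabla s$ and Proposition \ref{nabla} give $Q(s)=\|\nabla s\|_{L^2}^2$. By density this holds on all of $\cD$. Thus $\nabla$ is closed, it is a metric connection, and $\nabla^*\nabla\phi_j=\lambda_j\phi_j$. Along a recovery sequence, the covariant derivatives converge weakly and their norms converge, so they converge strongly. This verifies Definition \ref{def conv}, and it applies in particular to $\phi_{i,j}$.

Finally, let $\nabla'$ be a metric connection extending $\nabla$. A bounded $s\in\cD(\nabla')$ satisfies \eqref{weak} with $\theta=\nabla's$, so $s\in\cD$. These sections form a core of $\nabla'$, hence $\nabla'=\nabla$.
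\end{proof}

\begin{prop}\label{YM}
In Theorem \ref{main1}, suppose that $\|F_i\|_{L^2}$ is bounded. Then $F_i$ subconverges weakly to some $F\in L^2(\Lambda^2T^*X\otimes{\rm End}\,E)$, and $\|F\|_{L^2}\le\liminf_i\|F_i\|_{L^2}$ along the subsequence. This $F$ is the curvature of $\nabla$ in the sense that
\begin{align*}
\big(\langle\nabla s,t\rangle,d^*\beta\big)_{L^2}=\int\big\langle\langle Fs,t\rangle-\langle\nabla s\wedge\nabla t\rangle,\beta\big\rangle
\end{align*}
for bounded $s,t\in\cD$ and $\beta=f\,df_1\wedge df_2$, where $f,f_1,f_2$ are test functions. If the $\nabla_i$ are Yang-Mills connections, then also
\begin{align*}
\big(F,\nabla(s\otimes t^*)\wedge df\big)_{L^2}=0.
\end{align*}
\end{prop}
\begin{proof}
The bundles ${\rm End}\,E_i$ converge to ${\rm End}\,E$ by means of the sections $\phi_{i,j}\otimes\phi_{i,k}^*$. This gives $F$. Both identities hold on $X_i$. Insert uniformly bounded recovery sequences for $s$ and $t$; their derivatives converge strongly. The forms $d^*\beta_i$ converge weakly to $d^*\beta$, because the Hessians of the test functions converge weakly \cite{Ho1,AH}. So every term passes to the limit.
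\end{proof}

\begin{ex}\label{ex1}
An $L^1$ bound cannot replace \eqref{UI}. Divide $X_i=\R^2/\Z^2$, $i\ge2$, into $i^2$ equal squares, and use polar coordinates $(\varrho,\vartheta)$ about each center. Put $\alpha=i^{-2}$ and $\epsilon=e^{-1/\alpha}/(4i)$. Let $\zeta(\varrho)$ be smooth, supported in $[\epsilon/2,1/(3i)]$, equal to $1$ on $[\epsilon,1/(4i)]$ and monotone on the two remaining intervals. On the trivial line bundle put
\begin{align*}
\nabla_i=d+\sqrt{-1}A_i,\qquad A_i=\alpha\zeta(\varrho)\,d\vartheta\quad\text{in each square}.
\end{align*}
Then $\|F_i\|_{L^1}=4\pi$, the $A_i$ are bounded in $L^2$, and $A_i\to0$ in $L^1$. If a subsequence converged as in Definition \ref{def conv}, the constant section $1$ would subconverge to a parallel unit section. We would then have $\lambda_1(\nabla_i)\to0$ along a subsequence.

However, on each annulus $\Omega=\{\epsilon\le\varrho\le1/(4i)\}$ the variable $\tau=\log\varrho$ runs through an interval of length $1/\alpha$. Hence
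\begin{align*}
\int_\Omega|\nabla_is|^2\ge\iint\left((\partial_\tau|s|)^2+\alpha^2|s|^2\right)d\tau\,d\vartheta\ge c\alpha\int\sup_\tau|s|^2d\vartheta\ge c\int_\Omega|s|^2.
\end{align*}
If $\lambda_1(\nabla_i)\to0$, then $|\phi_{i,1}|\to1$ in $L^2$ by Kato's inequality. The total area of the annuli tends to $\pi/16$, so this is a contradiction. Products with tori give examples in every dimension.
\end{ex}

\begin{ex}\label{ex2}
The volume bound is needed in Theorems \ref{main1} and \ref{main2}. Let $X_i$ be the product of a fixed torus and a circle of length $1/i$. For the flat line bundle with holonomy $-1$ around the circle, $\lambda_1(\nabla_i)=\pi^2i^2$.
\end{ex}

\section{Applications to Hermitian-Einstein bundles}\label{sec HE}
In this section we prove Theorem \ref{main3}. As in \cite{DS,Li,GSTW}, the algebraic object is built from limits of holomorphic sections.

\subsection{The limit variety}
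We use \cite{LS}, together with the construction in \cite{DS} on which it is based, in the following form. The embeddings $X_i\to\PP^M$ are given by sections $z_0,\ldots,z_M$ of $L_i$ with $C^{-1}\le\sum|z_a|^2\le C$ and $|\nabla z_a|\le C$. They converge uniformly to a homeomorphism of $X$ onto a normal variety. The images converge to this variety as cycles, with multiplicity one. Hence
\begin{align*}
\omega_i=\omega_{FS}+\sqrt{-1}\partial\db\varphi_i,\qquad\varphi_i=-\log\sum|z_a|^2,
\end{align*}
and $\varphi_i$ converges uniformly to a continuous $\omega_{FS}$-plurisubharmonic function $\varphi$ on $X$. It defines a continuous metric on $L=\cO_X(1)$. Holomorphic sections of $L_i^k$ with bounded $L^2$ norm are uniformly Lipschitz, and they subconverge uniformly to elements of $H^0(X,\cO(k))$. We denote by $R=\bigoplus R_k$ the homogeneous coordinate ring of $X$.

The integers $L_i^n$ and $\deg E_i=c_1(E_i)\cdot L_i^{n-1}$ are bounded, so we may assume that they are constant. Then $V=\vol X_i$ and $\mu_i=\mu$ are constant too. With $\mu_k=\mu+nk$ and $\gamma=(2\pi)^n/(n-1)!$, we have
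\begin{align}
r\mu_kV=\gamma\deg E_i(k),\qquad\nabla_i^*\nabla_i=2\db^*\db+\mu_k\quad\text{on }E_i(k)=E_i\otimes L_i^k.\label{kahler}
\end{align}
The Chern-Weil formula reads $\|F_i\|_{L^2}^2=r\mu^2V-c_n\,{\rm ch}_2(E_i)\cdot L_i^{n-2}$ with $c_n>0$. Thus the energy is bounded.

By a diagonal argument, Theorem \ref{main1} applies to all $E_i(k)$ and $E_i^*(k)$ at once. For monomials $z^I$ of degree $k$, the sections $\phi_{i,j}\otimes z^I$ are uniformly bounded and have bounded energy, so we may assume that they converge. This gives an isometric embedding of $E\otimes L^k$ into the limit of $E_i(k)$, compatible with strong convergence. It is onto because the ranks agree. In the same way the limit of $E_i^*(k)$ is $E^*\otimes L^k$.

We also use Maruyama's boundedness theorem \cite{Mar}, \cite[Theorem 4.4]{Lan}. Consider the slope semistable reflexive sheaves on the fibers of a smooth projective family of finite type. Those whose Hilbert polynomials have the two leading coefficients fixed, and the third bounded below, form a bounded family.

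The $X_i$ are smooth of fixed degree in $\PP^M$, so they belong to such a family of manifolds. The bundles $E_i$ and $E_i^*$ are semistable. The energy bounds $|c_1(E_i)^2\cdot L_i^{n-2}|$, and the Hodge index theorem then bounds $|c_1(E_i)\cdot c_1(X_i)\cdot L_i^{n-2}|$. By the Riemann-Roch formula, Maruyama's theorem applies. We may thus assume that the Hilbert polynomials $P$, $P'$, $P_0$ of $E_i$, $E_i^*$, $\cO_{X_i}$ do not depend on $i$. Moreover, for $k\ge k_0$ and all $i$, the twists by $L_i^k$ are globally generated and have no higher cohomology.

Pass to a subsequence along which orthonormal bases of $H^0(E_i(k))$ converge for all $k\ge0$. Let $\sN_k\subset L^2(E\otimes L^k)$ be the span of the limits, and put
\begin{align*}
\sM_k={\rm Ker}(\nabla^*\nabla-\mu_k)\subset L^2(E\otimes L^k).
\end{align*}
By \eqref{kahler}, $\sM_k$ is the set of strong limits of sequences $s_i$ with $\|\db s_i\|_{L^2}\to0$. By \eqref{kato} the $s_i$ can be chosen uniformly bounded. Thus $\sN=\bigoplus\sN_k\subset\sM=\bigoplus\sM_k$ are graded $R$-modules, and $\dim\sN_k=P(k)$ for $k\ge k_0$. We define $\sN'$ in the same way from $E_i^*$. For the trivial bundle, the corresponding space lies between $R_k$ and $H^0(X,\cO(k))$. Hence $X$ has Hilbert polynomial $P_0$.

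\subsection{Norms of holomorphic sections}
Put $\Box=\sqrt{-1}\Lambda\partial\db=-\frac12d^*d$ on functions. Let $s\neq0$ be a holomorphic section of a Hermitian-Einstein bundle over $X_i$ with Einstein constant $c$. Then
\begin{align*}
\nu_s=\Box\log|s|^2+c
\end{align*}
is a nonnegative measure of mass $cV$. For a line bundle it equals $2\pi[{\rm div}\,s]\wedge\omega_i^{n-1}/(n-1)!$. If $s=s_1\wedge\cdots\wedge s_q$ and $\pi$ is the orthogonal projection onto the span of the holomorphic sections $s_a$, then the curvature formula for subbundles gives
\begin{align}
\nu_s=|\db\pi|^2\quad\text{on }\{s\neq0\}.\label{sff}
\end{align}

\begin{lem}\label{log}
Let $s_i$ be uniformly bounded holomorphic sections as above, with $c$ fixed. Suppose that $|s_i|$ converges strongly to a function $|s|$ which is not identically zero. Then $\log|s|^2\in L^1(X)$, and $\nu_{s_i}$ converges weakly to the measure $\nu_s$ determined by
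\begin{align}
\int f\,d\nu_s=\int\left(\log|s|^2\,\Box f+cf\right)\quad\text{for all test functions }f.\label{nu}
\end{align}
\end{lem}
\begin{proof}
The difference between $\log|s_i|^2$ and its mean is $-\int_0^\infty e^{t\Box}(\nu_{s_i}-c)\,dt$. By the heat kernel bound and the uniform spectral gap for functions, this is bounded in $L^p$ for $1<p<n/(n-1)$. The means are bounded above. They are bounded below because $|s|\not\equiv0$. So $\log|s_i|^2$ is bounded in $L^p$. Its truncations converge by (iv), hence $\log|s_i|^2\to\log|s|^2$ in $L^1$. Every weak limit of $\nu_{s_i}$ therefore satisfies \eqref{nu}, and (iii) shows that it is unique.
\end{proof}

In particular a homogeneous $0\neq f\in R$ is nonzero almost everywhere, so proper subvarieties of $X$ have measure zero. By \eqref{nu} we also have $\nu_{fs}=\nu_f+\nu_s$.

For a prime divisor $Y\subset X$, put
\begin{align*}
\nu_Y=\frac{2\pi}{(n-1)!}[Y]\wedge(\omega_{FS}+\sqrt{-1}\partial\db\varphi)^{n-1}.
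\end{align*}
This is a Bedford-Taylor product \cite{BT}, computed on a resolution of $Y$. Since $\varphi$ is bounded, $\nu_Y$ has mass $\gamma\deg Y$ and gives no mass to proper subvarieties of $Y$. So the $\nu_Y$ are mutually singular.

\begin{lem}\label{div}
For homogeneous $0\neq f\in R$ we have $\nu_f=\sum_Y{\rm ord}_Y(f)\,\nu_Y$.
\end{lem}
\begin{proof}
Represent $f$ by a polynomial. Regard $T_i^q=[{\rm div}(f|_{X_i})]\wedge\omega_i^q$ as closed positive currents of bounded mass on $\PP^M$. They satisfy
\begin{align*}
T_i^{q+1}=\omega_{FS}\wedge T_i^q+\sqrt{-1}\partial\db(\varphi_iT_i^q).
\end{align*}
Proper intersections of cycles are continuous, so $T_i^0\to\sum{\rm ord}_Y(f)[Y]$. Extend $\varphi$ continuously to $\PP^M$. Then $\sup_{X_i}|\varphi_i-\varphi|\to0$, so the recursion passes to the limit. The limit recursion is the definition of the Bedford-Taylor product. The case $q=n-1$ proves the lemma.
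\end{proof}

For such an $f$ and for $b\ge1$, put
\begin{align*}
\chi_i=\min\{1,(2+b^{-1}\log|f|^2)_+\}\quad\text{on }X_i,
\end{align*}
and define $\chi$ on $X$ by the same formula. For fixed $b$ these functions are uniformly Lipschitz and vanish near $\{f=0\}$. Integration by parts gives
\begin{align*}
\int|d\chi_i|^2=-\frac2b\int\chi_i\,\Box\log|f|^2\le\frac Cb.
\end{align*}
As $b\to\infty$, $\chi\to1$ almost everywhere. So \eqref{kahler}, \eqref{lsc} and the lower semicontinuity of $Q$ give the following criterion.

\begin{lem}\label{crit}
Let $s\in L^2(E\otimes L^k)$. Suppose that for every $b$ the section $\chi s$ is a strong limit of sections $s_i$ with $\limsup_i\|\db s_i\|_{L^2}^2\le C/b$. Then $s\in\sM_k$.
\end{lem}

We have no lower bound for the curvature of $E_i$, so H\"ormander's estimate does not produce its sections. Instead we compare the Riemann-Roch formula with a sharp pointwise bound, as in Berman's local Morse inequalities \cite{Ber}.

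\begin{prop}\label{span}
The spaces $\sN_k\otimes L^{-k}$, $k\ge0$, together span $E_x$ for almost every $x$. The same holds for $\sN'$ and $E^*$.
\end{prop}
\begin{proof}
Let $p_t$ be the kernel of $e^{t\Box}$. If $s\in H^0(E_i(k))$ and $\|s\|_{L^2}=1$, then $\nu_s\ge0$ and Jensen's inequality give
\begin{align*}
\log|s|^2(x)\le t\mu_k+\int p_t(x,\cdot)\log|s|^2\le t\mu_k+\int p_t(x,\cdot)\log p_t(x,\cdot).
\end{align*}
Heat kernels satisfy uniform Gaussian bounds \cite{LY}, and they converge under pointed measured Gromov-Hausdorff convergence \cite{AHT}. So the resulting bound for $|s|^2$ holds almost everywhere on $X$, for all unit vectors $s\in\sN_k$.

Take $t=1/k$. We get $|s|^2\le Ck^n$. If the tangent cone at $x$ is $\R^{2n}$, the same facts applied to the rescaled spaces show that the last integral is $-n\log(2\pi t)-n+o(1)$ as $t\to0$. Since $t\mu_k\to n$, we obtain $|s|^2(x)\le(1+o(1))(k/2\pi)^n$, uniformly in $s$.

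Let $r'(x)\le r$ be the dimension of the span, and let $s_a$ be an orthonormal basis of $\sN_k$. The endomorphism $\sum_as_a(x)\otimes s_a(x)^*$ has rank at most $r'(x)$. Its norm is the maximum of $|s(x)|^2$ over unit vectors $s\in\sN_k$. By the Riemann-Roch formula and Fatou's lemma,
\begin{align*}
\frac{rV}{(2\pi)^n}=\lim_{k\to\infty}\frac{P(k)}{k^n}=\lim_{k\to\infty}\frac1{k^n}\int\sum_a|s_a|^2\le\frac1{(2\pi)^n}\int r'.
\end{align*}
Hence $r'=r$ almost everywhere. The proof for $E^*$ is the same.
\end{proof}

\subsection{The limit sheaf}
Let $s\in\sM_l$ and $t\in\sN'_k$ with $k>|\kappa|$. The pairing $t(s)$ is a limit of sections of $L_i^{k+l}$ whose $\db$ tends to zero in $L^2$. By H\"ormander's estimate for the line bundles $L_i^{k+l}$, it is also a limit of holomorphic sections. Thus
\begin{align}
t(s)\in H^0(X,\cO(k+l)).\label{pair}
\end{align}
By Proposition \ref{span}, for some large $k$ there are $s_1,\ldots,s_r\in\sN_k$ and $t_1,\ldots,t_r\in\sN'_k$ with $\det(t_a(s_b))\not\equiv0$. This determinant is nonzero almost everywhere. So $s\mapsto(t_a(s))_a$ embeds $\sM$ in the finitely generated module $\bigoplus_lH^0(X,\cO(k+l))^{\oplus r}$. Therefore $\sN$ is finitely generated and torsion-free of rank $r$. By symmetry so is $\sN'$.

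Let $\cG$ and $\cG'$ be the associated sheaves, and put
\begin{align*}
\cE=(\cG')^*.
\end{align*}
This sheaf is reflexive. The frames $s_a$ identify its fibers with those of $E$ almost everywhere. By \eqref{pair}, $\sM_k\subset H^0(X,\cE(k))$ and $\cG\subset\cE$. The Hilbert polynomials of $\cG$, $\cG'$ and $\cO_X$ are $P$, $P'$ and $P_0$. Since $X$ is normal, it follows that
\begin{align*}
\deg\cG=\deg E_i=-\deg\cG'=\deg\cE.
\end{align*}
So $\cE/\cG$ is supported in codimension at least two, and $\cG^{**}=\cE$.

\begin{proof}[Proof of Theorem \ref{main3}(1)]
Let $0\neq s\in H^0(X,\cE(k))$. We must show that $s\in\sM_k$. For large $d$, choose $f_1,f_2\in R_d$ which annihilate $\cE/\cG$ and whose divisors have no common component. Then $f_js\in H^0(X,\cG(k+d))=\sN_{k+d}$. By Lemma \ref{log}, $\log|s|^2$ is integrable. In the sense of \eqref{nu},
\begin{align*}
\Box\log|s|^2+\mu_k=\nu_{f_1s}-\nu_{f_1}=\nu_{f_2s}-\nu_{f_2}.
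\end{align*}
The negative part of this measure is dominated by both $\nu_{f_1}$ and $\nu_{f_2}$. These are mutually singular by Lemma \ref{div}, so the measure is nonnegative. Hence $\log|s|^2\le e^{\Box}\log|s|^2+\mu_k$, and $s$ is bounded.

Let $\sigma_i\to f_1s$ be holomorphic sections, and define $\chi_i$ using $f_1$. Then $\chi_i\sigma_i/f_1\to\chi s$. For fixed $b$ the functions $|d\chi_i|/|f_1|$ are uniformly bounded, so
\begin{align*}
\limsup_i\int|\db(\chi_i\sigma_i/f_1)|^2\le\|s\|_{L^\infty}^2\limsup_i\int|d\chi_i|^2\le\frac Cb.
\end{align*}
By Lemma \ref{crit}, $s\in\sM_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}(2)]
Let $\cS\subset\cE$ be a saturated subsheaf of rank $q$, where $0<q<r$. For large $k$, choose generically independent $s_1,\ldots,s_q\in\sN_k\cap H^0(X,\cS(k))$, and holomorphic sections $s_{a,i}\to s_a$. Let $\sum m_YY$ be the divisor of $s=s_1\wedge\cdots\wedge s_q$ as a section of $\det(\cS(k))$. Its degree is $\deg\cS(k)$.

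Fix $Y$, and take a homogeneous $f\in R$ with ${\rm ord}_Y(f)=1$. At the generic point of $Y$ the sheaf $\cG=\cE$ is free. So $gs=f^{m_Y}s'$, where $g\in R$ is homogeneous, ${\rm ord}_Y(g)=0$, and $s'$ is a sum of wedge products of elements of $\sN$. Lemma \ref{log} applies to $s$ and $s'$, and gives
\begin{align*}
\nu_g+\nu_s=m_Y\nu_f+\nu_{s'}.
\end{align*}
Restrict this to $Y$ and use Lemma \ref{div}. We get $\nu_s\ge m_Y\nu_Y$, and hence
\begin{align}
\nu_s\ge\sum_Ym_Y\nu_Y.\label{mass}
\end{align}
By \eqref{kahler}, the two sides have masses $\gamma q\deg\cE(k)/r$ and $\gamma\deg\cS(k)$. Thus $\cE$ is semistable.

Suppose that $\cS$ and $\cE$ have the same slope. Then \eqref{mass} is an equality. Choose $t_1,\ldots,t_q$ in some $\sN'_l$ with $\det(t_a(s_b))\not\equiv0$. Choose a homogeneous $0\neq f\in R$ vanishing on the zeros of this determinant and on every $Y$ with $m_Y>0$. The approximating determinants converge uniformly. So on the support of the cutoff function $\chi_i$ defined by $f$, the $s_{a,i}$ are uniformly independent for large $i$.

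Let $\pi_i$ and $\pi$ be the orthogonal projections onto the spans of the $s_{a,i}$ and of the $s_a$. They are expressed by the Gram matrices, so $\chi_i\pi_i\to\chi\pi$ strongly. By \eqref{sff} and Lemma \ref{log},
\begin{align*}
\lim_i\int\chi_i^2|\db\pi_i|^2=\int\chi^2d\nu_s=0.
\end{align*}
Let $\tau\in\sM$ be homogeneous, and take uniformly bounded $\tau_i\to\tau$ with $\|\db\tau_i\|_{L^2}\to0$. Then $\limsup_i\|\db(\chi_i\pi_i\tau_i)\|_{L^2}^2\le C/b$. By Lemma \ref{crit}, $\pi\tau\in\sM$.

So $\pi$ is an idempotent endomorphism of the graded module $\sM$. By (1) it is an endomorphism of $\cE$. Its image is saturated and agrees generically with $\cS$, hence equals $\cS$. We have shown that every saturated subsheaf of the same slope is a direct summand. Therefore $\cE$ is polystable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}(3)]
Take $k\ge k_0$ such that $\sN_k$ generates $\bigoplus_{l\ge k}\sN_l$. The convergent orthonormal bases present $E_i$ and $\cG$ as quotients of $\cO_{\PP^M}(-k)^{\oplus P(k)}$. For large $l$, the surjections
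\begin{align*}
\C^{P(k)}\otimes H^0(\PP^M,\cO(l))\to H^0(E_i(k+l))
\end{align*}
converge to the surjection onto $\sN_{k+l}$, which has the same dimension. So their kernels converge. This is convergence to $\cG$ in the Grassmannian embedding of the Quot scheme.

The comparison with $\cH$ is the usual separatedness argument. The pair $(\cG,\cH)$ lies in the closure of the constructible set of pairs of isomorphic quotients. Hence there are flat families $\mathcal{A}$ and $\mathcal{B}$ over a discrete valuation ring with residue field $\C$, whose special fibers are $\cG$ and $\cH$ and whose generic fibers are isomorphic. If $t$ is a uniformizer, we may assume $t^a\mathcal{A}\subset\mathcal{B}\subset\mathcal{A}$.

Consider sheaves of dimension at most $n$ on $\PP^M$, modulo those of dimension at most $n-2$. The semistable objects of a given slope form an abelian category of finite length which is closed under extensions \cite[Section 1.6]{HL}. By (2) it contains $\cG$ as well as $\cH$. So it contains $\mathcal{B}/t^a\mathcal{B}$ and $\mathcal{A}/t^a\mathcal{A}$, and also the cokernel $\mathcal{C}=\mathcal{A}/\mathcal{B}$ of the map between them. In the exact sequence
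\begin{align*}
0\to{\rm Ker}(t|_{\mathcal{C}})\to\cH\to\cG\to{\rm Coker}(t|_{\mathcal{C}})\to0
\end{align*}
the outer terms have the same Jordan-H\"older factors. So $\cG$ and $\cH$ have the same factors outside codimension two. Since $X$ is normal and $\cE$ is polystable, $({\rm gr}\,\cH)^{**}\cong({\rm gr}\,\cG)^{**}\cong\cE$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}(4)]
Let $Z$ be the union of the support of $\cE/\cG$ and the set where $\cG'$ is not locally free. It has codimension at least two, and $\cE$ is locally free outside $Z$. For $x_0\notin Z$ and large $k$, there are $s_a\in\sN_k$ and $t_a\in\sN'_k$, $1\le a\le r$, with $\det(t_a(s_b))(x_0)\neq0$. The approximating holomorphic sections are uniformly bounded, and their pairings converge uniformly. So on a fixed neighborhood of $x_0$ the $s_{a,i}$ form a frame, whose Gram matrix satisfies $C^{-1}\le H_i\le C$. It remains to show that the $H_i$ are equicontinuous. We use an oscillation argument familiar from harmonic maps; compare \cite{BS}.

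For a constant unit vector $\xi$, the functions $\xi^*H_i\xi$ and $\xi^*H_i^{-1}\xi$ are squared norms of bounded local holomorphic sections of Hermitian-Einstein bundles. So they satisfy $\Box(\cdot)\ge-C$. Fix finitely many $\xi$ such that the numbers $\xi^*H\xi$ determine a Hermitian matrix $H$. For $x$ near $x_0$, put $M_\xi(\rho)=\sup_{B(x,\rho)}\xi^*H_i\xi$. For large $J$ there is $\rho\in\{4^{-J-1},\ldots,4^{-2J}\}$ with
\begin{align*}
\sum_\xi\left(M_\xi(4\rho)-M_\xi(\rho)\right)\le C/J.
\end{align*}
Apply the weak Harnack inequality to $M_\xi(4\rho)-\xi^*H_i\xi$. It shows that the mean of $|H_i-\bar H|$ over $B(x,\rho)$ is at most $C/J$, where $\bar H$ is the mean of $H_i$. The function
\begin{align*}
\tr(\bar H^{-1}H_i+\bar HH_i^{-1})-2r
\end{align*}
is comparable to $|H_i-\bar H|^2$ and satisfies $\Box(\cdot)\ge-C$. By the mean value inequality it is at most $C/J$ on $B(x,\rho/2)$. The constants in both inequalities are uniform under the lower Ricci bound. So the oscillation of $H_i$ on $B(x,4^{-2J}/2)$ is at most $CJ^{-1/2}$. Since $H_i$ converges strongly in $L^2$, it converges uniformly near $x_0$. Dividing the frames by $z_a^k$, where $z_a(x_0)\neq0$, gives the assertion for $E_i$.
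\end{proof}

\end{document}
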